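\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cond}{cond}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fail}{\mathrm{fail}}

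\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation and conventions}
\newtheorem*{outline}{Outline of the paper}

\title[The Hasse norm principle for $A_4$-quartic extensions]{The Hasse norm principle for $A_4$-quartic extensions of an arbitrary global function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a global function field. We give asymptotic formulae for the number of $A_4$-quartic extensions of $k$ with discriminant of degree $2n$, and for the number of these that fail the Hasse norm principle. There is no hypothesis on the genus, the characteristic or the size of the constant field. Up to an explicit factor of period two, the proportion of failures is asymptotic to a positive constant times $n^{-1/2}$ in odd characteristic, and times $n^{-5/2}$ or $n^{-7/2}$ in characteristic two. The main ingredient is a bound for the average $2$-torsion in the Jacobians of cyclic triple covers, which in odd characteristic we obtain by counting sections of conic bundles.
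\end{abstract}

\maketitle

\section{Introduction}

A finite extension $K/k$ of global fields satisfies the \emph{Hasse norm principle} if
\[ k^\times\cap N_{K/k}\mathbb{A}_K^\times=N_{K/k}K^\times .\]
Hasse proved that cyclic extensions do so, and that biquadratic extensions need not. The frequency of failure among abelian extensions of number fields has been studied by Frei, Loughran and Newton \cite{FLN} and by Rome \cite{Rom}, among others. In degree four, the only non-abelian Galois group for which the principle can fail is $A_4$ \cite{Kun}. We call a separable quartic extension with this group an \emph{$A_4$-quartic}.

These extensions are hard to count even with no norm condition. Over $\mathbb{Q}$, Loughran and Paterson \cite{LP} proved the lower bound predicted by Malle, and an upper bound with a larger exponent is given in \cite{BSTTTZ}. Over $\FF_q(t)$, with $q$ sufficiently large and prime to $6$, the topology of Hurwitz spaces gives the order of magnitude (Landesman and Levy \cite{LL}) and the leading constant (Santens \cite{San}).

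The statistics of the Hasse norm principle in this family were taken up by Deopurkar, Newton, Thatte and Winter \cite{DNTW}. Let $N_k(n)$ be the number of isomorphism classes of $A_4$-quartic extensions of $k$ with discriminant of degree $2n$, and let $N_k^{\fail}(n)$ count those that fail the principle. They prove that, in characteristic at least $5$ and for $n$ large in terms of $\epsilon$,
\begin{equation}\label{eq:DNTW}
\limsup_{s\to\infty}\ N^{\fail}_{\FF_{q^s}(t)}(n)\big/N_{\FF_{q^s}(t)}(n)\le(4+\epsilon)n^{-1/3}.
\end{equation}
Here the constant field grows before $n$ does, so nothing follows for any one base field.

In this paper we determine both counts asymptotically over every global function field. Let $k$ have characteristic $p$ and constant field $\FF_q$. Put $b=1$ if $q\equiv2\pmod3$ and $b=2$ otherwise, and put
\[
\beta=\begin{cases}b+1&\text{if $p$ is odd,}\\ 2b+2&\text{if }p=2,\end{cases}
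\qquad
\delta(n)=\begin{cases}2&\text{if }q\equiv1\pmod 4,\\ 1&\text{if $q\not\equiv1\pmod4$ and $b=2$,}\\ 1+(-1)^n&\text{if $q\not\equiv1\pmod4$ and $b=1$.}\end{cases}
\]
For a place $v$, define the local mass $M_v(u)=\frac1{12}\sum_\rho u^{d(\rho)\deg v/2}$. The sum is over continuous homomorphisms $\rho$ from the absolute Galois group of $k_v$ to $A_4$, and $d(\rho)$ is the discriminant exponent of the associated quartic algebra. Define $M_v^{\fail}(u)$ by keeping only the $\rho$ with cyclic image.

\begin{theorem}\label{thm:main}
For every global function field $k$ and every $\epsilon>0$,
\begin{align*}
N_k(n)&=c\,n^{\beta-1}q^n\bigl(1+O(n^{-1+\epsilon})\bigr),\\
N_k^{\fail}(n)&=c^{\fail}\,n^{b-1/2}q^n\bigl(\delta(n)+O(n^{-1/2+\epsilon})\bigr),
\end{align*}
where $c$ and $c^{\fail}$ are the positive real numbers
\[
c=\lim_{u\uparrow1/q}\frac{(1-qu)^{\beta}\prod_vM_v(u)}{2\,|\mu_3(k)|\,\Gamma(\beta)},\qquad
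c^{\fail}=\lim_{u\uparrow1/q}\frac{(1-qu)^{b+1/2}\prod_vM^{\fail}_v(u)}{2\,|\mu_3(k)|\,\Gamma(b+\frac12)}.
\]
If $\delta(n)=0$, then $N_k^{\fail}(n)=0$.
\end{theorem}

Write $q_v=q^{\deg v}$ and $\zeta(u)=\prod_v(1-u^{\deg v})^{-1}$, and let $\zeta^*=\lim_{u\to1/q}(1-qu)\zeta(u)$. Put $\gamma_v=0$ if $q_v\equiv2\pmod 3$ and $\gamma_v=2$ otherwise.

\begin{corollary}\label{cor:main}
If $p$ is odd, then
\[
\frac{N_k^{\fail}(n)}{N_k(n)}=\frac{\Gamma(b+1)}{\Gamma(b+\frac12)}\,\frac{\delta(n)}{\sqrt{\zeta^*n}}\,
\prod_v\Bigl(1-\frac1{2(q_v+1+\gamma_v)}\Bigr)\Bigl(1-\frac1{q_v}\Bigr)^{-1/2}+O(n^{-1+\epsilon}).
\]
If $p=2$, the proportion is $(c^{\fail}/c)\,\delta(n)\,n^{-b-3/2}+O(n^{-b-2+\epsilon})$.
\end{corollary}

The same method gives the sharp form of \eqref{eq:DNTW}, with the limits in the original order.

\begin{proposition}\label{prop:largeq}
For $p\ge5$, the left side of \eqref{eq:DNTW} equals $\frac{16}{3\sqrt\pi}\,n^{-1/2}+O(n^{-1})$.
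\end{proposition}

We sort the quartics by their cubic resolvent $F$, as in \cite{Bai,CT,LP}, and count those with a given $F$ by Poisson summation, as in \cite{Wri,FLN,AO}. Failure of the norm principle is a condition at every ramified place. In odd characteristic we expand it as a divisor sum and pair complementary divisors by a reciprocity law, a device familiar from the biquadratic case \cite{Rom}. Weil's theorem then gives an asymptotic formula for each $F$, with an error proportional to the $2$-torsion of the class group of $F$. This factor is what confines \cite{LP} to resolvents of small discriminant.

The central step is therefore Theorem~\ref{thm:torsion}, which bounds the $2$-torsion on average. Following \cite{BSTTTZ}, we represent a $2$-torsion class by a small element of square norm. We regard that element as a binary quadratic form $Q$, and $F$ as a binary cubic form $f$, so that their resultant is a square. (This choice of coordinates was suggested by the appearance of $2$-torsion in the work of Leslie and Pollack \cite{LePo}.) The cyclic forms $f$ make up a linear space of dimension two, so for fixed $Q$ the condition defines a \emph{conic}. There are about as many forms $Q$ as fields $F$, and on average each conic has very few points of the required height. In characteristic two the Cartier operator takes the place of the conic.

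\begin{outline}
Section~\ref{sec:prelim} sets up the Poisson formula and computes its local factors. Section~\ref{sec:torsion} bounds the average $2$-torsion. In Section~\ref{sec:fixed} we count quartics with a fixed resolvent, and in Section~\ref{sec:average} we average the resulting main terms. The three results above are deduced in Section~\ref{sec:proof}.
\end{outline}

\begin{notation}
Let $Y$ be the smooth projective curve with function field $k$. Degrees are taken over $\FF_q$. For an effective divisor $\fa$ we put $|\fa|=q^{\deg\fa}$, and write $\omega(\fa)$ and $\tau(\fa)$ for its numbers of places and of effective subdivisors. For a section $s$, the notation $v\mid s$ means that $s$ vanishes at $v$. In computations at $v$, the letter $t$ is a uniformiser and $x=u^{\deg v}$. For $g=\sum g_iu^i$ we put $[u^i]g=g_i$ and $\|g\|_\varrho=\sum|g_i|\varrho^i$. For series attached to $v$, we write $g\approx g'$ if $\|g-g'\|_{q^{-9/10}}\ll q_v^{-4/3}$.

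Implied constants may depend on $k$ and $\epsilon$, and $\epsilon$ may change from line to line. We use freely the estimates
\[
\sum_{\deg v=d}q_v^{-1}=\frac1d+O(q^{-d/2}),\qquad \sum_{v\mid\fa}q_v^{-1}\le\log\log(3+\deg\fa)+O(1),\qquad \tau(\fa)\ll|\fa|^\epsilon .
\]
The curve $Y$ has $O(q^d)$ effective divisors of degree $d$, and the same positive number of line bundles in each degree. A line bundle of degree $d\ge0$ has at most $q^{d+1}$ sections.
\end{notation}

\section{Preliminaries}\label{sec:prelim}

\subsection{Local conditions}

The following criterion is due to Kunyavski\u{\i} \cite{Kun}; see also \cite[Lemma~2.1]{DNTW}. We give a proof that covers all characteristics.

\begin{lemma}\label{lem:HNP}
An $A_4$-quartic fails the Hasse norm principle if and only if all decomposition groups in its Galois closure are cyclic.
\end{lemma}

\begin{proof}
Let $J=\ZZ[A_4/C_3]/\ZZ$. By Tate--Nakayama duality, the group of local norms modulo global norms is dual to the kernel of $H^2(A_4,J)\to\prod_vH^2(D_v,J)$, where the $D_v$ are the decomposition groups \cite[\S11.6]{Vos}. The restriction $H^2(A_4,\ZZ)\to H^2(C_3,\ZZ)$ is bijective and $H^3(C_3,\ZZ)=0$, so $H^2(A_4,J)=H^3(A_4,\ZZ)=\ZZ/2\ZZ$. The non-zero class survives on any subgroup containing the Sylow subgroup $V_4$, and dies on $C_3$. It also dies on $C_2$, which acts freely on $A_4/C_3$, so that $H^2(C_2,J)=H^3(C_2,\ZZ)=0$.
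\end{proof}

Let $F/k$ be a cyclic cubic extension with group $\langle\sigma\rangle$, and let $\pi\colon C\to Y$ be the corresponding cover. Write $m(F)$ for the degree of its conductor. Every $\FF_2[\sigma]$-module splits as $M=M^\sigma\oplus M^\circ$, where $M^\circ=(\sigma+\sigma^2)M=\ker(1+\sigma+\sigma^2)$. With $F_v=F\otimes_kk_v$, put
\[
H=\Hom(\mathbb{A}_F^\times/F^\times,\pm1)^\circ,\qquad H_v=\Hom(F_v^\times,\pm1)^\circ,\qquad H^*=(F^\times/F^{\times2})^\circ ,
\]
all characters being continuous. For $\xi_v\in H_v$, let $r_v(\xi_v)$ be half the valuation of the norm of its conductor. For $\xi\in H$, let $r(\xi)=\sum_vr_v(\xi_v)\deg v$.

The conjugates of a non-trivial $\xi\in H$ cut out an $A_4$-extension of $k$. By class field theory this gives a three-to-one map from $H\setminus\{1\}$ onto the isomorphism classes of $A_4$-quartics with resolvent $F$. The permutation representation of the quartic is $1\oplus\operatorname{Ind}\xi$, so its discriminant has degree $2(m(F)+r(\xi))$.

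At a split place we write $\xi_v=(\xi_1,\xi_2,\xi_3)$ and $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ for $\alpha\in H^*$. In both cases the product of the components is trivial. Call $\xi_v$ \emph{cyclic} if it is trivial, or if $v$ splits and some $\xi_i$ is trivial. This holds exactly when $D_v$ is cyclic.

Call $\alpha\in H^*$ \emph{even} at $v$ if its valuations above $v$ are all even, and \emph{odd} otherwise. In the odd case $v$ splits and exactly one $\alpha_i$ has even valuation. Let $\fb(\alpha)$ be the sum of the odd places. Since $\sigma$ acts trivially on degrees and on constants modulo squares, the unramified $\xi\in H$ and the $\alpha\in H^*$ with $\fb(\alpha)=0$ both form groups of order
\[h(F)=|\Pic(C)[2]^\circ|.\]
In particular, at most $3^{\omega(\fb)}h(F)$ elements have $\fb(\alpha)=\fb$, and so
\begin{equation}\label{eq:trivial}
\sum_{\deg\fb(\alpha)\le j}|\fb(\alpha)|^{-1}\ll(j+1)^3h(F).
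\end{equation}

\subsection{Poisson summation}

Let $H_v^{\rm ur}\subset H_v$ be the unramified subgroup. It has order $4$ if $v$ splits and is trivial otherwise. For a finitely supported function $w_v$ on $H_v$, put $\hat w_v(\alpha)=|H_v^{\rm ur}|^{-1}\sum_{\xi_v}w_v(\xi_v)\xi_v(\alpha)$. The group $H^*$ is discrete and cocompact in $(\mathbb{A}_F^\times/\mathbb{A}_F^{\times2})^\circ$, with annihilator $H$. So, if almost every $w_v$ is the indicator function of $H_v^{\rm ur}$, then
\begin{equation}\label{eq:poisson}
\sum_{\xi\in H}\prod_vw_v(\xi_v)=\sum_{\alpha\in H^*}\prod_v\hat w_v(\alpha).
\end{equation}
The normalisation is correct because both sides equal $h(F)$ when every $w_v$ is that indicator function. The formula extends coefficientwise to weights in $\mathbb{C}[[x]]$ whose constant term is that function.

Let $Z_v(\alpha)$ be the transform of the weight $x^{r_v(\xi_v)}$, and $Z_v^{\fail}(\alpha)$ the transform of its restriction to cyclic $\xi_v$. Let $Z(\alpha)$ and $Z^{\fail}(\alpha)$ be the products over $v$. For $a\in k_v^\times$ of even valuation, scaled by a square to be a unit, put
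\[T_v(a)=\sum_{\psi}\psi(a)x^{\cond\psi},\]
where $\psi$ runs over the non-trivial quadratic characters of $\cO_v^\times$. If $p$ is odd, then $T_v(a)=(\frac av)x$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item If $\alpha$ is odd at $v$, then $Z_v(\alpha)=0$. If $\alpha$ is even at $v$ and $p$ is odd, then $Z_v(\alpha)=1+\sum_iT_v(\alpha_i)$ for split $v$, and $Z_v(\alpha)=1$ for other $v$.
\item If $v$ does not split, then $Z_v^{\fail}(\alpha)=1$. If $v$ splits, then
\[
Z_v^{\fail}(\alpha)=\begin{cases}1+\frac12\sum_iT_v(\alpha_i)&\text{if $\alpha$ is even at $v$,}\\ \frac12T_v(\alpha_i)&\text{if only $\alpha_i$ has even valuation.}\end{cases}
\]
\item Let $p=2$. Then $T_v(1)\approx q_vx^2$, and $\|T_v(a)\|_\varrho\le2q_v\varrho^{2\deg v}$ for $\varrho\le q^{-9/10}$. If $da/a$ does not vanish at $v$, then $T_v(a)=-x^2$.
\item Let $p=2$, and let $l_1<l_2<\cdots$ be the positive integers prime to $6$. Then $Z_v(1)\approx1+3q_vx^2+q_v^2x^3$ for split $v$, and $Z_v(1)\approx1+q_v^2x^3$ for inert $v$. For ramified $v$,
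\[Z_v(1)=1+\sum_{i\ge1}(q_v^i-q_v^{i-1})x^{(l_i+1)/2}.\]
If $\alpha$ is even at $v$ and $d\alpha/\alpha$ has no zero above $v$, then $Z_v(\alpha)\approx1$ for unramified $v$ and $Z_v(\alpha)=1-x$ for ramified $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The vanishing holds because $r_v$ is invariant under $H_v^{\rm ur}$. Let $p$ be odd. If $v$ does not split, then $k_v$ and $F_v$ have the same square classes, so $H_v$ is trivial. If $v$ splits, there are three non-trivial cosets of $H_v^{\rm ur}$, each with $r_v=1$.

(2) At a split place, the cyclic characters form three subgroups that meet pairwise trivially. The first consists of the $(1,\psi,\psi)$, which have $r_v=\cond\psi$ and take the value $\psi(\alpha_1)$ at $\alpha$. It contributes $2(1+T_v(\alpha_1))$ if $\alpha_1$ has even valuation, and $0$ otherwise. Add the three contributions, subtract $2$ and divide by $4$.

(3) In characteristic $2$, the unit filtration on units modulo squares has a copy of the residue field at each odd level and nothing at even levels. A unit $a$ is non-trivial at level $1$ exactly when $da/a$ does not vanish. There are thus $q_v^i$ characters of conductor at most $2i$, and the assertions follow by orthogonality.

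(4) If $v$ splits, a ramified $\xi_v$ has conductors $2i,2i,2i'$ in some order, with $i'\le i$. Then $r_v=2i+i'$, and at most $3q_v^{i+i'}$ cosets of $H_v^{\rm ur}$ are of this kind. The same holds for inert $v$ with $i'=i$. The terms with $i\ge2$ have sum $\approx0$. For split and inert $v$ respectively, the terms with $i=1$ are
\[3(q_v-1)x^2+(q_v-1)(q_v-2)x^3\quad\text{and}\quad(q_v^2-1)x^3\]
if $\alpha=1$. They are $-3x^2+2x^3$ and $-x^3$ if $d\alpha/\alpha$ has no zero above $v$. At a ramified place, $\sigma$ acts on level $l$ by the $l$th power of a primitive cube root of unity. So exactly the levels $l_i$ occur in $H_v$, which gives the remaining formulae.
\end{proof}

\subsection{Euler products}

Let $n$ be large and put $R=q^{-1}\exp(1/\log n)$. Call a product $\prod_v(1+g_v)$, with $g_v\in x\,\mathbb{C}[[x]]$, \emph{mild} if
\[
\|g_v\|_R\ll q_v^{-1}\exp(3\deg v/\log n)\quad\text{and}\quad\Bigl\|\sum_{\deg v=d}g_v\Bigr\|_R\ll nq^{-d/3}
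\]
for all $v$ and $d$. Altering $O(n)$ factors, subject to the first bound, preserves mildness.

\begin{lemma}\label{lem:mild}
A mild product $G$ has $\|G\|_R\ll n^\epsilon$. In particular $[u^i]G\ll n^\epsilon q^i\exp(-i/\log n)$.
\end{lemma}

\begin{proof}
The norm is submultiplicative. By the first bound, the places of degree at most $10\log n$ contribute $(\log n)^{O(1)}$. For the others we use $\log(1+g_v)=g_v+O(\|g_v\|_R^2)$. The two bounds show that the sum of these logarithms has norm $O(1)$.
\end{proof}

Mildness will come from Weil's theorem in the following form. Let $m(F)\le n$, and let $\psi$ be a Hecke character of $k$ or $F$ of finite order, with conductor of degree $O(n)$. If $\psi$ does not come from an extension of constants, then $\sum_{\deg w=d}\psi(w)\ll nq^{d/2}$. The bound persists if we omit the places of $F$ above non-split places of $k$. It applies to non-trivial elements of $H$, because characters that come from the constants are $\sigma$-invariant.

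\section{Cyclic triple covers and their $2$-torsion}\label{sec:torsion}

For odd $p$, put $h^+(F)=h(F)$. For $p=2$, put $h^+(F)=1+\sum_\alpha2^{\iota(\alpha)}$. Here $\alpha$ runs over the non-trivial elements of $H^*$ with $\fb(\alpha)=0$, and $\iota(\alpha)$ is the number of ramified places of $F$ at which $d\alpha/\alpha$ vanishes. Thus $h^+(F)\ge h(F)\ge1$.

\begin{theorem}\label{thm:torsion}
We have $\sum_{m(F)=m}h^+(F)\ll(m+1)^{b-1+\epsilon}q^m$.
\end{theorem}

We may assume that $m$ is large. Then $C$ is geometrically connected, of genus $m+O(1)$.

\subsection{Binary cubic forms}

We use the structure theorem for triple covers, which holds in every characteristic \cite{CE,Woo}. The bundle $E=(\pi_*\cO_C/\cO_Y)^\vee$ has rank $2$ and degree $m$. The map $z\mapsto1\wedge z\wedge z^2$ is a section $f$ of $\Sym^3E\otimes\det E^{-1}$, and $C$ is canonically its zero scheme in $\PP(E)=\operatorname{Proj}\Sym E$, with $\cO(1)|_C=\omega_{C/Y}$. In particular $f$ vanishes nowhere on $Y$.

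The automorphism $\sigma$ acts on $E$ and fixes $f$. By the normal basis theorem, its minimal polynomial on the generic fibre is $\sigma^2+\sigma+1$. There are three cases.
\begin{enumerate}
\item[(I)] If $q\equiv1\pmod3$, then $E=L_1\oplus L_2$ is a sum of eigenbundles, numbered so that $\deg L_1\le\deg L_2$. We put $e=0$.
\item[(II)] If $p=3$, put $L_2=\ker(\sigma-1)$ and $L_1=E/L_2$. Then $\sigma-1$ induces a non-zero map $e\colon L_1\to L_2$, so again $\deg L_1\le\deg L_2$.
\item[(III)] If $q\equiv2\pmod3$, then $E$ is the direct image of a line bundle of degree $m/2$ on $Y_{\FF_{q^2}}$. Over $\FF_{q^2}$ we are in case (I), with $L_1$ and $L_2$ conjugate.
\end{enumerate}
Let $X_1,X_2$ be local generators of $L_1,L_2$, with $X_1$ lifted to $E$ in case (II). The $\sigma$-invariant cubic forms are
\[
f=a_1(X_1^3-e^2X_1X_2^2)+a_2X_2^3 .
\]
They form a subbundle $U$ of rank $2$ and degree $m$, and on each fibre of $\PP(E)$ they give a pencil without base points. The coefficient $a_1$ of our form is a global section of $L_1^2L_2^{-1}$, and it is non-zero because $C$ is geometrically irreducible. So $a=\deg L_1^2L_2^{-1}$ lies in $[0,m/2]$, with $a=m/2$ in case (III). The subbundle $a_1=0$ has degree $m-a$, so $U$ has $O(q^m)$ sections.

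\begin{proposition}\label{prop:oneE}
Fix $(E,\sigma)$. The sum of $h^+(F)$ over the sections $f$ of $U$ that define cyclic covers as above is
\[\ll m^\epsilon q^m\bigl(1+m(a+1)q^{-a/3}\bigr).\]
\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{thm:torsion}]
The stabiliser of $f$ in $\Aut(E,\sigma)$ is $\Aut(C/Y)$, so a cover gives at least $|\Aut(E,\sigma)|/3$ sections $f$. It therefore suffices to show that $\sum|\Aut(E,\sigma)|^{-1}\ll1$, the sum being over pairs with given $m$ and $a$. In cases (I) and (III) there are $O(1)$ pairs. In case (II) there are $O(1)$ choices of $L_1$, $L_2$ and the extension class, because $\deg L_2\ge\deg L_1$. There are then at most $|\Hom(L_1,L_2)|$ choices of $e$, and $\Hom(L_1,L_2)$ embeds in $\Aut(E,\sigma)$.
\end{proof}

\subsection{From $2$-torsion to conics}

Until \S\ref{ss:two} we assume that $p$ is odd. Given $f$ and a non-trivial $\eta\in\Pic(C)[2]^\circ$, choose a line bundle $N$ on $Y$ of least degree such that $\cO(1)\otimes\eta\otimes\pi^*N$ has a non-zero section $s$. Write $\deg N=-m/3-j$. Then $\deg\dv s=m-3j$, and $j\ge-O(1)$ by Riemann--Roch.

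Since $\pi_*\cO_C(2)=\Sym^2E$, a trivialisation of $\eta^2$ makes $s^2$ the restriction to $C$ of a section
\[Q=\mu X_1^2+DX_1X_2+\nu X_2^2\]
of $\Sym^2E\otimes N^2$. The graded pieces that contain $\mu$, $D$ and $\nu$ have degrees
\begin{equation}\label{eq:degrees}
2a/3-2j\ \le\ m/3-2j\ \le\ 2(m-a)/3-2j .
\end{equation}
In cases (I) and (II), $\mu$ is a global section of $(L_1N)^2$.

The resultant $R_Q(f)$ of $Q$ and $f$ is a quadratic form on $U$ with values in $\cM^2$, where $\cM=(\det E)^2\otimes N^3$ has degree $m-3j$. Explicitly, if $Q=\prod_{i=1}^2(\alpha_iX_1+\beta_iX_2)$ over an extension of $\cO_v$ and $P_i=(\beta_i,-\alpha_i)$, then $R_Q(f)=f(P_1)f(P_2)$. In particular $R_Q(X_2^3)=\mu^3$. If $Q$ is non-zero modulo $v$, then so are both linear forms $f\mapsto f(P_i)$, as the pencil has no base points. The discriminant of $R_Q$ is the square of the determinant of these two forms. It equals
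\[
\Delta=\Delta_1\Delta_2^2,\qquad\text{where}\quad\Delta_1=D^2-4\mu\nu,\quad\Delta_2=D^2-\mu\nu-e^2\mu^2 .
\]
In all three cases $\Delta_1$ and $\Delta_2$ are everywhere non-degenerate quadratic forms on $\Sym^2E\otimes N^2$, defined over $\FF_q$, with values in a line bundle of degree $2m/3-4j$.

The divisor of $R_Q(f)$ is $2\pi_*\dv s$. The norm of $\eta$ is trivial and that of $\omega_{C/Y}$ is $(\det E)^2$, so $\pi_*\dv s$ is the divisor of a section of $\cM$. As $R_Q$ is cubic in $Q$, we can scale $Q$ by a constant to arrange that
\[R_Q(f)=y^2,\qquad 0\neq y\in H^0(\cM).\]
Call a triple $(Q,f,y)$ obtained in this way a \emph{solution}. Together with $N$ it determines $\eta$, so it is enough to count solutions.

\begin{lemma}\label{lem:solutions}
Let $(Q,f,y)$ be a solution, and let $\fg$ be the divisor on $Y$ along which $Q$ vanishes.
\begin{enumerate}
\item The section $\Delta_1$ is non-zero. In particular $j\le m/6$.
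\item The divisor $\fg$ is reduced, and $v(y)=2$ for $v\mid\fg$.
\item If $v\nmid\Delta_1$, then $v(f(P_1))$ and $v(f(P_2))$ are even.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise $Q$ is generically $\gamma$ times the square of a linear form, with $\gamma\in k^\times$. Ramification indices are odd, so $\dv\gamma$ is even. Then $\eta$ is pulled back from $Y$, hence $\sigma$-invariant, hence trivial.

(2) If $v\mid\fg$, then $2\dv s\ge\pi^*v$, whereas $\dv s\not\ge\pi^*v$ by the minimality of $N$. Hence $\pi^*v=3w$ and $w(s)=2$. It follows that $v(\fg)=1$ and $v(y)=2$.

(3) Over an unramified extension of $\cO_v$, the $P_i$ are disjoint sections of $\PP(E)$. If $P_i$ meets $C$, then $v(f(P_i))$ is the intersection number, which is the order of $Q|_C$ at that point.
\end{proof}

\begin{lemma}\label{lem:conic}
A rank $3$ bundle on $Y$ with an everywhere non-degenerate quadratic form valued in $\cL$ has $O(1+q^{\deg\cL/2})$ nowhere vanishing isotropic sections.
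\end{lemma}

\begin{proof}
If there is one, the associated smooth conic bundle has a section, so it is the bundle of lines in some $\mathcal W$ of rank $2$. Each isotropic section $w$ then gives a line subbundle $\ell\subset\mathcal W$, which determines $w$ up to $\FF_q^\times$. The normal bundle of the corresponding section is $\ell^{-1}\otimes\mathcal W/\ell\cong w^\perp/w$, whose square is $\cL$. So all the $\ell$ have the same degree, and they fall into $O(1)$ isomorphism classes. If $\ell_0$ is one of them, then
$|\Hom(\ell,\mathcal W)|\le|\Hom(\ell,\ell_0)|\,|\Hom(\ell,\mathcal W/\ell_0)|\ll1+q^{\deg\cL/2}$.
\end{proof}

We reduce to this lemma by covering the points of the conic with lattices, as is done over $\ZZ$ in \cite{HB}. Call $v$ \emph{simple} for $Q$ if $v(\Delta_1\Delta_2)=1$. Then $R_Q$ has rank one modulo $v$, and we let $\lambda_v(Q)=\pm1$ be the quadratic character of its non-zero values.

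\begin{lemma}\label{lem:types}
Fix $Q$ with $\Delta\ne0$. At each place $v$, the solutions $(Q,f,y)$ can be divided into at most $v(\Delta)+1$ types, and into at most $1+\lambda_v(Q)$ types if $v$ is simple, in such a way that $O(q^{3j}|\fg|)$ solutions have any prescribed types at all places.
\end{lemma}

\begin{proof}
Put $\phi=y^2-R_Q(f)$ and $d=v(\Delta)$. A type will be a sublattice of $(U\oplus\cM)\otimes\cO_v$ that contains $(f,y)$, and on which $\phi$ is $t^{d-2v(\fg)}$ times a unimodular form.

Suppose $v\nmid\fg$. In suitable coordinates $R_Q=\varepsilon f_1^2+\varepsilon't^df_2^2$ with units $\varepsilon,\varepsilon'$. If $\varepsilon$ is a square, we take the lattices
\[t^i\mid y-\sqrt\varepsilon f_1,\qquad t^{d-i}\mid y+\sqrt\varepsilon f_1\qquad(0\le i\le d).\]
If it is not, a solution can exist only for even $d$, and it lies in the lattice $t^{d/2}\mid y,f_1$.

Suppose moreover that $v$ is simple. We claim that $y$ is a unit. If $v(\Delta_1)=1$, then $v(R_Q(f))$ is at most $1$ because $f$ is primitive, and it is even. If $v(\Delta_2)=1$, the two linear forms $f\mapsto f(P_i)$ have determinant of valuation $1$, and are proportional modulo $t$. Were $y$ not a unit, both values $f(P_i)$ would be divisible by $t$, hence by $t^2$ by Lemma~\ref{lem:solutions}(3). This would force $t\mid f$, so the claim holds. Consequently $\varepsilon$ is a square, and only $i=0$ and $i=d$ are needed.

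Suppose $v\mid\fg$. Then $y=t^2y'$ with $y'$ a unit, and $R_Q=t^3R'$, where $R'$ is primitive with discriminant of valuation $d-6$. Since $v(R'(f))=1$, we have $d\le7$. If $d=6$, then $R'=f_1f_2$ in suitable coordinates, and we impose $t\mid f_1$ or $t\mid f_2$. If $d=7$, then $R'=\varepsilon f_1^2+\varepsilon'tf_2^2$. Here $t\mid f_1$ and $\varepsilon'$ is a square, and we impose also one of the two conditions $t\mid y'\pm\sqrt{\varepsilon'}f_2$.

A choice of types at all places defines a bundle with an everywhere non-degenerate form valued in $\cM^2(2\fg-\dv\Delta)$. This line bundle has degree $6j+2\deg\fg$. The section $(f,y)$ vanishes nowhere, so Lemma~\ref{lem:conic} applies.
\end{proof}

\subsection{A sieve bound}

Fix $N$ and a reduced divisor $\fg$ with $j+\deg\fg\le m/100$. In case (III), let $\Omega$ be the set of sections $Q$ of $\Sym^2E\otimes N^2(-\fg)$. In cases (I) and (II), let $\Omega$ be the set of those with one given non-zero value of $\mu$. Write $\EE$ for the mean over $\Omega$. Let $\cB$ consist of the places dividing $\fg$, those dividing $\mu$ in cases (I) and (II), and those dividing $e$ in case (II). It has total degree $O(m)$.

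If $\Delta\neq0$, let $W(Q)$ be the product of $(v(\Delta)+1)^2$ over the places that lie in $\cB$ or are not simple. If $\Delta=0$, let $W(Q)=0$. Put $d_0=m/(\log m)^3$.

\begin{lemma}\label{lem:sieve}
For $v\notin\cB$, let $g_v$ be a function of $Q$ modulo $t^2$, with values in $[0,2]$, that equals $1$ unless $v$ is simple. Then
\[
\EE\Bigl(W\prod_{v\notin\cB}g_v\Bigr)\ll m^\epsilon|\fg|^\epsilon(1+\exp\Sigma),\qquad\text{where}\quad\Sigma=\sum_{v\notin\cB,\ \deg v\le d_0}\EE(g_v-1).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:degrees} and Riemann--Roch, the free coefficients of $Q$, divided locally by $\fg$, are equidistributed modulo every divisor of degree at most $m/4$. Put $\fD=\dv(\Delta_1\Delta_2)-4\fg$, which has degree at most $2m$. Each $\Delta_i$ is a monic quadratic in $D$, so the local density of the event $v(\fD)\ge i$ is $O(q_v^{-\lceil i/4\rceil})$. For $v\notin\cB$ the density of $v(\fD)\ge2$ is $O(q_v^{-2})$. Indeed, in cases (I) and (II) each $\Delta_i$ is linear in $\nu$ with unit slope, and in case (III) it is a non-degenerate ternary form. In every case the common zeros of $\Delta_1$ and $\Delta_2$ modulo $v$ have codimension at least $2$.

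We use Landreau's argument \cite{Lan}. A divisor of degree at most $2m$ has at most $32$ points of degree above $m/16$, and the rest of it is a sum of at most $33$ divisors of degree at most $m/8$. So its value of $\tau$ is $O(\tau(\fa)^{33})$ for some subdivisor $\fa$ of degree at most $m/8$.

Let $\fD_1$ be the sum of the places of $\fD$ that lie in $\cB$ or have degree above $d_0$, and let $\fD_2=\lfloor\fD/2\rfloor$. Take both to be zero if $\Delta=0$. Summing over $\fa$ and using the densities above, we find for each fixed $K$ that
\[
\EE\,\tau(\fD_1)^K+\EE\,\tau(\fD_2)^K\ll_K\prod_{v\in\cB\text{ or }d_0<\deg v\le m}\bigl(1+O_K(q_v^{-1})\bigr)\ll_K(\log m)^{O_K(1)}.
\]
Now $W\prod_{\deg v>d_0}g_v\le49^{\omega(\fg)}\tau(\fD_1)^4\tau(\fD_2)^8$. By H\"older's inequality it remains to bound the mean of $\prod g_v^{1+\epsilon}$, the product being over $v\notin\cB$ of degree at most $d_0$.

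Write $g_v^{1+\epsilon}=1+h_v$, and expand the product over sets $S$ of such places. Put $J=\lceil(\log m)^2\rceil$. For $|S|\le J$, equidistribution gives $\EE\prod_Sh_v=\prod_S\EE h_v$. If $\omega$ of these places are simple, the terms with $|S|>J$ have sum at most $4^\omega\mathbf 1_{\omega>J}$ in absolute value. The event $\omega>J$ has probability at most $(O(\log m))^J/J!$, which is smaller than any power of $1/m$. Landreau's argument gives $\EE\,16^\omega\ll m^{O(1)}$. By Cauchy--Schwarz these terms have mean $O(1)$. Likewise $\sum_{|S|>J}\prod_S|\EE h_v|\ll1$. Hence
\[\EE\prod g_v^{1+\epsilon}=\prod(1+\EE h_v)+O(1).\]
Since $\EE h_v=\EE(g_v-1)+O(\epsilon/q_v)$, with a constant independent of $\epsilon$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:oneE} in odd characteristic}

The trivial classes contribute $O(q^m)$. For each $j$ there are $O(1)$ bundles $N$. We divide the solutions into five groups.

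\emph{Solutions with $\Delta_2=0$.} Here $R_Q$ has rank one. Let $U_0\subset U$ be its kernel and $\bar f$ the image of $f$ in $U/U_0$. Then $\dv R_Q(f)=3\fg+2\dv\bar f$ is even, so $\fg=0$. Hence $U/U_0$ has degree $m-3j$ and $U_0$ has degree $3j$. Lemma~\ref{lem:conic}, applied to $\Delta_2$, leaves $O(q^{m/3-2j})$ choices of $Q$. By Lemma~\ref{lem:solutions}(3), $\dv\bar f$ is even away from $\Delta_1$. So there are $O(q^{(m-3j)/2+\epsilon m})$ choices of $\bar f$, each with $O(q^{3j})$ lifts. The sum over $j$ is $O(q^{5m/6+\epsilon m})$.

\emph{Solutions with $\mu=0$ in cases (I) and (II).} Here $D\ne0$ is a global section, and
\[y^2=a_1^2(\nu^3-e^2\nu D^2)-a_1a_2D^3 .\]
If $v\mid a_1$, then $C$ passes through the point $X_2=0$ above $v$. Smoothness gives $v(a_1)=1$ and shows that $X_2$ has a simple zero on $C$ there. As $Q=X_2(DX_1+\nu X_2)$ has even order, $v\mid D$. Thus $a_1$ divides $D$.

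Fix $a_1$ and $Q$, so that $y$ determines $f$, and let $v\mid D$. If $v\nmid\nu$, the equation confines $y$ to $1+(\frac\nu v)$ classes modulo $t^{3v(D)}$. If $v\mid\nu$, then $v\mid\fg$ and $t^2\mid y$. In this case $v(D)=1$, since otherwise $v(\nu)=1$ and the right side would have odd valuation. So $y$ lies in at most $\prod_{v\mid D,\,v\nmid\nu}(1+(\frac\nu v))$ classes modulo $3\dv D-\fg$, and each class contains $O(q^{3j}|\fg|)$ sections of $\cM$.

The mean of $|\fg|\prod_{v\mid D,\,v\nmid\nu}(1+(\frac\nu v))$ over the residues of $\nu$ at the places of $D$ is at most $2^{\omega(\dv D)}$. By \eqref{eq:degrees}, each system of residues is attained by $O(q^{2(m-a)/3-2j}\prod_{v\mid D}q_v^{-1})$ forms $Q$ with the given $D$. The sum of $2^{\omega(\dv D)}$ over the pairs $(a_1,D/a_1)$ is $O((a+1)mq^{m/3-2j})$. In all we get $O((a+1)mq^{m-2a/3-j})$, whose sum over $j$ is acceptable.

\emph{Remaining solutions with $j+\deg\fg>m/100$.} From now on $\Delta\neq0$, and $\mu\ne0$ in cases (I) and (II). All three degrees in \eqref{eq:degrees} are then at least $\deg\fg$, so there are $O(q^{m-6j}|\fg|^{-3})$ forms $Q$. By Lemma~\ref{lem:types}, the number of solutions with given $j$ and $\fg$ is
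\begin{equation}\label{eq:basic}
\ll q^{m-3j}|\fg|^{-2}\times(\text{mean number of choices of types}).
\end{equation}
There are at most $\tau(\dv\Delta)\ll q^{\epsilon m}$ choices of types. So the range $j+\deg\fg>m/100$ contributes $O(q^m)$. Outside it we may use Lemma~\ref{lem:sieve}.

\emph{Case (III), or $\mu$ not a square.} Take $g_v=1+\lambda_v(Q)$ at simple places. In case (III), multiplying $Q$ by a non-square unit changes the sign of $\lambda_v$, so $\Sigma=0$. In the other cases $\lambda_v=(\frac\mu v)$, and so $\EE(g_v-1)=2(\frac\mu v)q_v^{-1}+O(q_v^{-2})$. This quadratic character is either $(-1)^{\deg v}$ or subject to Weil's bound. Estimating trivially at $\cB$ and in degrees up to $10\log m$, we get $\Sigma\le O(\log\log m)$. The mean in \eqref{eq:basic} is therefore $O(m^\epsilon|\fg|^\epsilon)$, and the sum over $j$ and $\fg$ is $O(m^\epsilon q^m)$.

\emph{Cases (I) and (II) with $\mu=\mu_0^2\neq0$.} Now $\lambda_v=1$ outside $\cB$, but most choices of types contain no solution. Write locally $R_Q=\mu^3a_2^2+Ta_1a_2+T'a_1^2$ and put
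\[y_\pm=2\mu^3a_2+Ta_1\pm2\mu_0^3y,\qquad\text{so that}\qquad y_+y_-=\Delta a_1^2 .\]
The first two terms of $y_\pm$ are the derivative of $R_Q$ along the subbundle $a_1=0$. Thus $y_\pm$ are global sections of $(L_1N)^3\otimes\cM$, which has degree $m+a-6j$. It follows that the degree of $\min(\dv y_+,\dv\Delta)$ takes at most $2a+1$ values. At a simple place outside $\cB$ the two types are $t^{v(\Delta)}\mid y_+$ and $t^{v(\Delta)}\mid y_-$, and this minimum has multiplicity $v(\Delta)$ or $0$ accordingly.

At the other places, fix both the type and the multiplicity of the minimum. This can be done in at most $W(Q)$ ways. We detect the condition on the degree by a Fourier integral, following Hooley \cite{Hoo}. The number of choices of types that contain a solution is then at most
\[
\frac{2a+1}{2\pi}\int_0^{2\pi}W(Q)\prod_{v\notin\cB\text{ simple}}\bigl|1+\exp(i\vartheta\,v(\Delta)\deg v)\bigr|\,d\vartheta .
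\]
Apply Lemma~\ref{lem:sieve} for each $\vartheta$. Each of the two kinds of simple place has density $q_v^{-1}+O(q_v^{-2})$, and $|1+\exp(i\vartheta)|\le\frac32+\frac12\cos\vartheta$. Hence
\[
\exp\Sigma\ll\exp\sum_{d\le d_0}\frac{2+\cos d\vartheta+\cos2d\vartheta}{2d}
\ll m\,\min\Bigl(m,\frac1{|\sin(\vartheta/2)|}\Bigr)^{1/2}\min\Bigl(m,\frac1{|\sin\vartheta|}\Bigr)^{1/2}.
\]
By Cauchy--Schwarz, the integral of this bound is $O(m\log m)$. As $\mu_0$ vanishes on $\fg$, there are $O(q^{m-a/3-5j}|\fg|^{-3})$ forms $Q$ in this group. Their contribution is
\[\ll\sum_{j,\fg}(a+1)m^{1+\epsilon}q^{m-a/3-2j}|\fg|^{-2+\epsilon}\ll(a+1)m^{1+\epsilon}q^{m-a/3}.\]
This proves the proposition for odd $p$.\qed

\subsection{Proof of Proposition~\ref{prop:oneE} in characteristic two}\label{ss:two}

We are in case (I) or (III). In case (III) we extend the constants to $\FF_{q^2}$, and take norms of divisors there. Let $z_1,z_2\in\pi_*\cO_C$ be the eigenvectors dual to $X_1,X_2$. Then $z_1^2=a_1z_2$ and $z_2^2=a_2z_1$, and $\dv(a_1a_2)$ is the reduced branch divisor.

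Let $\alpha\ne1$ have $\fb(\alpha)=0$. The differential $d\alpha/\alpha$ determines $\alpha$. It is non-zero, regular and of trace zero, so
\[d\alpha/\alpha=\varphi_1/z_1+\varphi_2/z_2\qquad\text{with}\quad\varphi_i\in H^0(\omega_Y\otimes L_i).\]
It is fixed by the Cartier operator $\cC(\sum c_it^i\,dt)=\sum c_{2i+1}^{1/2}t^i\,dt$. As $1/z_1=a_2/z_2^2$ and $1/z_2=a_1/z_1^2$, this says that
\begin{equation}\label{eq:cartier}
\cC(a_2\varphi_1)=\varphi_2,\qquad\cC(a_1\varphi_2)=\varphi_1 .
\end{equation}
So neither $\varphi_i$ is zero. Put $\fg=\min(\dv\varphi_1,\dv\varphi_2)$ and $\fe=\lfloor\frac12\dv\varphi_1\rfloor$. The first equation gives $\fe\le\fg$. If $v\mid a_1$, then $d\alpha/\alpha$ vanishes above $v$ exactly when $v\mid\varphi_1$, and by the second equation this holds exactly when $v\mid\varphi_2$. The same is true with the indices exchanged. Hence $\iota(\alpha)\le\omega(\fg)$.

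For a line bundle $L$ and a divisor $\fa\ge0$, the operator $\cC$ kills $O(1+|L|/|\lceil\fa/2\rceil|)$ sections of $\omega_Y\otimes L^2(-\fa)$, where $|L|$ is the norm of a divisor of $L$. Indeed, the non-zero such sections have even divisors, and the ratio of any two is a square. Taking $L=L_2$ and $\fa=\dv\varphi_1$, we see that $(\varphi_1,\varphi_2)$ leaves $O(|\fe|\,|L_2|/|L_1|)$ choices of $a_2$.

In case (III), $\varphi_2$ and $a_1$ are the conjugates of $\varphi_1$ and $a_2$, and $\fg$ is defined over $\FF_q$. Given $\fg$ and $\fe$, there are $O(q^m/|\max(\fg,2\fe)|)$ choices of $\varphi_1$. Since $\max(\fg,2\fe)-\fe\ge\lceil\fg/2\rceil$, the sum of $2^{\iota(\alpha)}$ over all $(f,\alpha)$ is
\[\ll q^m\prod_v\Bigl(1+\sum_{i\ge1}4(i+1)^2q_v^{-2\lceil i/2\rceil}\Bigr)\ll q^m .\]

In case (I), $(a_1,\varphi_2)$ determines $\varphi_1$, and there are $O(|L_1|^2)$ such pairs. As $|L_1||L_2|=q^m$, it suffices to show that
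\begin{equation}\label{eq:cartiersum}
\sum_{a_1,\varphi_2}|\fe|\,2^{\omega(\fg)}\ll m^\epsilon|L_1|^2,
\end{equation}
the sum being over pairs with $\dv a_1$ reduced, $\varphi_1\ne0$ and $\fe\le\fg$.

Suppose first that $\deg\fg>m/20$. The sum of $|\fe|$ over all $\varphi_1\neq0$ is $O(m|L_1|)$. Given $\varphi_1$, there are $O(q^{\epsilon m})$ choices of $\fg$. The product $a_1\varphi_2$ vanishes on $\fg$ and has a prescribed image under $\cC$, so it has $O(|L_1|q^{-m/40})$ possible values, each with $O(q^{\epsilon m})$ factorisations. These terms are negligible in \eqref{eq:cartiersum}.

For $\deg\fg\le m/20$, fix $a_1$ and sum over $\fe$ and the support of $\fg$. Let $v\mid\fg$, put $i=v(\fe)$, and write $a_1\varphi_2=\sum c_lt^l\,dt$. The first $\max(1,2i)$ coefficients of odd index must vanish. If $v\nmid a_1$, then $c_0=0$ is a further condition. All these conditions are defined modulo a divisor of degree at most $3m/10<\deg L_2$, modulo which $\varphi_2$ is equidistributed. The mean over $\varphi_2$ of these terms is therefore at most
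\[
\prod_v\Bigl(1+2q_v^{v(a_1)-1}\sum_{i\ge0}q_v^{\,i-\max(1,2i)}\Bigr)\ll\prod_{v\mid a_1}\bigl(1+O(q_v^{-1})\bigr)\ll m^\epsilon .
\]
This proves \eqref{eq:cartiersum}. The trivial classes again contribute $O(q^m)$.\qed

\section{Quartics with a fixed resolvent}\label{sec:fixed}

Let $N(F,r)$ be the number of $\xi\in H$ with $r(\xi)=r$, and let $N^{\fail}(F,r)$ count those that are cyclic at every place. Put $\theta(r)=1+(-1)^{r(q-1)/2}$ if $p$ is odd, and $\theta(r)=1$ if $p=2$.

\begin{lemma}\label{lem:reciprocity}
If $p$ is odd, then
\[N^{\fail}(F,r)=\theta(r)\sum_{\deg\fb(\alpha)\le r/2}[u^r]Z^{\fail}(\alpha),\]
where the terms with $\deg\fb(\alpha)=r/2$ have weight $\frac12$.
\end{lemma}

\begin{proof}
Let $\fc$ be the sum of the places $v$ at which $\xi_v$ is ramified, so that $\deg\fc=r$. For $v\mid\fc$, exactly one component of $\xi_v$ is unramified. Put $\lambda_v=1$ if it is trivial and $\lambda_v=-1$ if not, and put $\lambda_\fb=\prod_{v\mid\fb}\lambda_v$. The indicator function of the everywhere cyclic $\xi$ is $2^{-\omega(\fc)}\sum_{\fb\le\fc}\lambda_\fb$.

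Let $\gamma\in H^*$ correspond to $\xi$ under Kummer theory. We apply the product formula to the Hilbert symbol $(\gamma,\sigma\gamma)$ over $F$. Only places above $\fc$ contribute. If $v\mid\fc$ and $\gamma_1$ is a unit, then $\gamma_3=\gamma_1\gamma_2$ modulo squares, and the contribution is
\[(\gamma_1,\gamma_2)(\gamma_2,\gamma_3)(\gamma_3,\gamma_1)=(\gamma_2,-\gamma_1)=(\tfrac{-1}v)\lambda_v .\]
Hence $\lambda_\fc=(-1)^{r(q-1)/2}$, and $\lambda_\fb+\lambda_{\fc-\fb}=\theta(r)\lambda_\fb$. So we may insert the factor $\theta(r)$ and restrict to $\deg\fb\le r/2$, with the stated convention.

For fixed $\fb$, we sum over $\xi$ by \eqref{eq:poisson}. At $v\nmid\fb$ the weight is $1$ on unramified characters and $x/2$ on ramified ones. This is the average over $H_v^{\rm ur}$ of the weight that defines $Z_v^{\fail}$. Its transform is therefore $Z_v^{\fail}(\alpha)$ for even $\alpha$ and $0$ for odd $\alpha$. At $v\mid\fb$ the weight is $\lambda_vx/2$ on ramified characters, which is the original weight minus that average. Its transform is $Z_v^{\fail}(\alpha)$ for odd $\alpha$ and $0$ for even $\alpha$. We obtain exactly the terms with $\fb(\alpha)=\fb$.
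\end{proof}

\begin{proposition}\label{prop:fixed}
Let $n$ be large and $m(F)+r=n$. Then
\begin{align*}
N^{\fail}(F,r)&=\theta(r)\,[u^r]Z^{\fail}(1)+O\bigl(n^\epsilon h(F)q^r/(r+1)\bigr),\\
N(F,r)&=[u^r]Z(1)+\begin{cases}O\bigl(n^\epsilon h(F)q^r/(r+1)\bigr)&\text{if $p$ is odd,}\\ O\bigl(n^\epsilon h^+(F)q^r\bigr)&\text{if }p=2.\end{cases}
\end{align*}
\end{proposition}

\begin{proof}
We must bound the terms with $\alpha\ne1$ in \eqref{eq:poisson} or in Lemma~\ref{lem:reciprocity}. Write $\fb=\fb(\alpha)$ and $j=\deg\fb$. Only $j=0$ occurs for $N(F,r)$, and only $j\le r/2$ for $N^{\fail}(F,r)$. When $p=2$, the latter holds because $u^{2j}$ divides $Z^{\fail}(\alpha)$.

\emph{Odd characteristic.} By Lemma~\ref{lem:local} and Weil's bound for the character of $F(\sqrt\alpha)/F$, the factors at $v\nmid\fb$ form a mild product. The factors at $v\mid\fb$ are $\pm x/2$. By Lemma~\ref{lem:mild}, each $\alpha$ contributes $O(n^\epsilon q^r|\fb|^{-1}\exp(-r/(2\log n)))$. Both estimates now follow from \eqref{eq:trivial}.

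\emph{All extensions in characteristic two.} The differential $d\alpha/\alpha$ has $O(n)$ zeros. By Lemma~\ref{lem:local}(4), $\|Z_v(\alpha)\|_{1/q}$ is at most $2+O(q_v^{-1})$ at the places counted by $\iota(\alpha)$. It is $1+O(q_v^{-1})$ at the other places that are ramified or lie below a zero, and $1+O(q_v^{-4/3})$ elsewhere. So $[u^r]Z(\alpha)\ll n^\epsilon2^{\iota(\alpha)}q^r$.

\emph{Failures in characteristic two.} Let $\fB$ be the sum of the places of $F$ above $\fb$ at which $\alpha$ has even valuation. Then $\dv\alpha\equiv\sigma\fB+\sigma^2\fB$ modulo $2$, and each $\fB$ comes from at most $h(F)$ elements $\alpha$. Let $\fB_0\le\fB$ be the part on which $d\alpha/\alpha$ vanishes. This differential still has $O(n)$ zeros. So Lemma~\ref{lem:local}(2) and (3) show that the factors at $v\nmid\fb$ form a mild product, and that $\|Z^{\fail}(\alpha)\|_R\ll n^\epsilon R^{2j}|\fB_0|$. Hence
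\[[u^r]Z^{\fail}(\alpha)\ll n^\epsilon q^r\exp\bigl(-(r-2j)/\log n\bigr)\,q^{-2j}|\fB_0| .\]
As $r+1\le2(j+1)(r-2j+1)$, it suffices to prove that
\begin{equation}\label{eq:spin}
\sum_{\alpha\neq1,\ \deg\fb(\alpha)=j}q^{-2j}|\fB_0|\ll n^\epsilon h(F)/(j+1).
\end{equation}

Put $\ell=(\log n)^3$. By \eqref{eq:trivial} we may assume that $j>4\ell$, and we may discard the terms with $\deg\fB_0\le j-\ell$. The terms for which $\fb$ has a place of degree at least $j-2\ell$ contribute $O(h(F)\ell^3/j)$, as one sees by summing over that place first. For each remaining term, we add places of $\fB_0$ one at a time until their total degree reaches $\ell$. This gives $\fB=\fS+\fB'$ with $\fS\le\fB_0$, where both summands have degree at least $\ell$.

Fix $\fS$, and let $X$ be the group of quadratic Hecke characters of $F$ of conductor at most $2\fS$. The ray class group of degree zero modulo $2\fS$ is finite and contains an elementary abelian $2$-group of order $|\fS|$, so $|X|\ge|\fS|\ge q^\ell$. At each place of $\fS$, the element $\alpha$ is a square times a unit congruent to $1$ modulo $t^2$. Evaluating $\psi\in X$ on the principal id\`ele $\alpha$ gives $\psi'(\fB')=\psi(\sigma\fS+\sigma^2\fS)$, where $\psi'=\psi^{\sigma+\sigma^2}\in H$. The number of possible $\fB'$ is therefore at most
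\[\frac1{|X|}\sum_{\psi\in X}\Bigl|\sum_{\mathfrak A}\psi'(\mathfrak A)\Bigr|,\]
where $\mathfrak A$ runs over the effective divisors on $C$ of degree $j'=j-\deg\fS$ that avoid all conjugates of $\fS$.

If $\psi'\ne1$, its $L$-series is mild, and the inner sum is $O(n^\epsilon q^{j'}\exp(-\ell/\log n))$. If $\psi'=1$, then $\psi$ is $\sigma$-invariant. It is then unramified, because $\fS$ is disjoint from $\sigma\fS$, and it is determined by the character $\psi\circ\pi^*$ of $\Pic(Y)$. So there are $O(1)$ such $\psi$. Finally, $C$ has $O(n^2q^i)$ effective divisors of degree $i\le n$, because $\zeta^3$ dominates its zeta function coefficientwise. The number of pairs $(\fS,\fB')$ is thus $O(n^5q^j\exp(-(\log n)^2))$, which proves \eqref{eq:spin}.
\end{proof}

\section{Averaging over the resolvent}\label{sec:average}

We treat the two counts together. In this section and the next, $Z_v$ denotes either $Z_v(1)$ or $Z_v^{\fail}(1)$, and $M_v$ denotes the corresponding mass. An Euler product $P=\prod_vP_v$ and numbers $\kappa$ and $b'$ are given by the following table.
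\begin{center}
\begin{tabular}{llccc}\toprule
Characteristic&Count&$P(u)$&$\kappa$&$b'$\\ \midrule
odd&all&$\zeta(u)$&$1$&$b$\\
odd&failures&$\zeta(u)^{1/2}$&$1/2$&$b$\\
two&all&$\zeta(qu^2)\zeta(q^2u^3)$&$2$&$2b$\\
two&failures&$\zeta(qu^2)^{1/2}$&$1/2$&$b$\\ \bottomrule
\end{tabular}
\end{center}

Let $\chi$ run over the Hecke characters of $k$ with $\chi^3=1$, so that each $F$ corresponds to two of them. The series $Z_v$ depends only on $\chi_v$, and makes sense for every local character of order dividing $3$. Put
\[
(A_v,G_v)=\begin{cases}(1,\ Z_v/P_v)&\text{if $\chi_v$ is unramified,}\\ (x^{\cond\chi_v}Z_v,\ 1/P_v)&\text{if $\chi_v$ is ramified.}\end{cases}
\]
With $A_\chi=\prod_vA_v$ and $G_\chi=\prod_vG_v$, we have
\begin{equation}\label{eq:factor}
u^{m(F)}\prod_vZ_v=A_\chi\,P\,G_\chi .
\end{equation}
The series $A_\chi$ has non-negative coefficients. It equals $u^{m(F)}$ except in the third row of the table, where $A_v\approx x+q_vx^2$ at ramified places. At unramified places, Lemma~\ref{lem:local} gives
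\begin{equation}\label{eq:G}
G_v\approx1+\min(\kappa,1)\bigl(\chi(v)+\bar\chi(v)\bigr)x',
\end{equation}
with $x'=x$ for odd $p$ and $x'=q_vx^2$ for $p=2$. So $G_\chi$ is mild whenever $0<m(F)\le n$.

Put $\bar A_v=\frac13\sum_{\chi_v}A_v$, and let $\EE_v$ denote the mean over $\chi_v$ with weights proportional to $A_v(1/q)$. Put $\delta_1(j)=1$ if $b=2$ and $\delta_1(j)=1+(-1)^j$ if $b=1$, and set
\[c_1=\frac3{|\mu_3(k)|}\lim_{u\uparrow1/q}(1-qu)^{b'}\prod_v\bar A_v(u),\qquad c_2=\prod_v\EE_vG_v(1/q).\]
The next lemma is a uniform version of the known counts of cyclic cubic extensions \cite{Wri,Lag}.

\begin{lemma}\label{lem:cubic}
The number $c_1$ is finite and positive. There is a constant $B$ such that, for every set $S$ of places of total degree at most $(\log j)^3$ and all functions $\phi_v$ with $|\phi_v|\le1$,
\[
\sum_\chi[u^j]A_\chi\cdot\prod_{v\in S}\phi_v(\chi_v)=q^jj^{b'-1}\Bigl(\frac{\delta_1(j)c_1}{\Gamma(b')}\prod_{v\in S}\EE_v\phi_v+O\bigl(B^{|S|}/j\bigr)\Bigr).
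\]
\end{lemma}

\begin{proof}
Put $\phi_v=1$ outside $S$, and $\hat A_v(a)=\frac13\sum_{\chi_v}\phi_v(\chi_v)\chi_v(a)A_v$. Poisson summation, normalised as in \eqref{eq:poisson} by comparing the unramified terms, shows that the generating series of the left side is
\begin{equation}\label{eq:poisson3}
\frac3{|\mu_3(k)|}\sum_{a\in k^\times/k^{\times3}}\prod_v\hat A_v(a).
\end{equation}
As $A_v$ is invariant under unramified twists, only the $O(3^{|S|})$ classes with $3\mid v(a)$ for all $v\notin S$ contribute. Every local factor is $O(1)$ on the disc $|u|\le q^{-9/10}$.

Suppose $p\neq3$. Let $L_a$ be the zeta function of the algebra $k[T]/(T^3-a)$ divided by $\zeta$. For $v\notin S$, let $n_v$ be the number of cube roots of $a$ in $k_v$. Then $\hat A_v(a)=1+(n_v-1)x$, except in the third row, where $\hat A_v(a)\approx1+(n_v-1)(x+q_vx^2)$. So the term of $a$ is $L_a(u)$, or $L_a(u)L_a(qu^2)$ in the third row, times a function that is holomorphic and $O(B^{|S|})$ on the disc.

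We have $L_1=\zeta(u)^2$ if $b=2$, and $L_1=\zeta(u)\zeta(-u)$ if $b=1$. If $b=2$ and $a$ is a non-cube constant, then $L_a$ has only simple poles in the disc, and they lie on $|u|=1/q$. For all other $a$, Weil's theorem shows that $L_a$ is a polynomial of degree $O((\log j)^3)$ with zeros on $|u|=q^{-1/2}$.

Suppose $p=3$. The group $\cO_v^\times$ has $q_v^{l-\lfloor l/3\rfloor}$ characters of order dividing $3$ and conductor at most $l+1$. Hence $\hat A_v(1)\approx1+q_vx^2+q_v^2x^3$ outside $S$. The term $a=1$ is therefore $\zeta(qu^2)\zeta(q^2u^3)$ times a holomorphic function that is $O(B^{|S|})$. If $a\ne1$, then $\hat A_v(a)=1-x^2$ away from $S$ and the $O((\log j)^3)$ zeros of $da/a$. So its term is holomorphic on the disc.

In all cases \eqref{eq:poisson3} is at most $\exp(O((\log j)^3))$ on the boundary circle. Its poles in the disc lie on $|u|=1/q$ and have order at most $b'$. Order $b'$ can occur only for $a=1$, at $u=1/q$ and, if $b=1$, at $u=-1/q$. When $b=1$, every $A_v$ is even in $u$, because only places of even degree can ramify. The residue theorem now gives the formula, with Cauchy's estimates bounding the terms of lower order.
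\end{proof}

\begin{proposition}\label{prop:average}
For $j\ge1$,
\[\sum_\chi[u^j]A_\chi\cdot G_\chi(1/q)=q^jj^{b'-1}\Bigl(\frac{\delta_1(j)c_1c_2}{\Gamma(b')}+O(j^{-1+\epsilon})\Bigr).\]
\end{proposition}

\begin{proof}
We may assume that $j$ is large. Expand $G_\chi=\sum_\fa g_\fa(\chi)u^{\deg\fa}$, where $g_\fa$ is a product of functions of the $\chi_v$ with $v\mid\fa$. Only characters with $0<m(F)\le j$ contribute. By Lemma~\ref{lem:mild} with $n=j$, truncating at $\deg\fa\le(\log j)^3$ changes $G_\chi(1/q)$ by $O(1/j)$. This is acceptable by the case $S=\emptyset$ of Lemma~\ref{lem:cubic}.

We apply that lemma to each remaining $g_\fa$. The coefficients of $G_v$ depend only on whether $v$ is split, inert or ramified, and $\|G_v-1\|_{1/q}\ll q_v^{-1}$. The errors therefore add up to $q^jj^{b'-2}$ times
\[\sum_{\deg\fa\le(\log j)^3}B^{\omega(\fa)}\frac{\sup|g_\fa|}{|\fa|}\ll(\log j)^{O(1)}.\]
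The main terms give the same truncation of $\prod_v\EE_vG_v(u)$ at $u=1/q$. The three unramified characters have equal weight, and the ramified ones have total weight $O(q_v^{-1})$. So \eqref{eq:G} gives $\EE_vG_v\approx1$, and the truncation is $c_2+O(1/j)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By \S\ref{sec:prelim}, $N_k(n)$ is $\frac13\sum_FN(F,n-m(F))$ with the trivial characters $\xi$ removed, and similarly for $N_k^{\fail}(n)$. By Theorem~\ref{thm:torsion}, the trivial characters and the errors in Proposition~\ref{prop:fixed} contribute $O(n^{b-1+\epsilon}q^n)$, or $O(n^{b+\epsilon}q^n)$ in the third row of the table. Both are acceptable.

There are finitely many unramified $F$, including the constant extension. For each of them, $Z(1)$ is $\zeta_F(u)$ or $\zeta_F(qu^2)\zeta(q^2u^3)$, and $Z^{\fail}(1)^2$ is $\zeta_F(u)$ or $\zeta_F(qu^2)$, up to factors holomorphic on $|u|\le q^{-9/10}$. Moreover $Z^{\fail}(1)^2$ dominates $Z^{\fail}(1)$ coefficientwise. So these fields contribute $O(q^n)$, or $O(nq^n)$ in the third row.

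Put $\theta=1$ when counting all extensions. By \eqref{eq:factor}, what remains is
\begin{equation}\label{eq:mainterm}
\frac16\sum_{\substack{j+r=n\\ j\ge1}}\theta(r)\sum_\chi[u^j]A_\chi\cdot[u^r](PG_\chi).
\end{equation}
Let $p_r=[u^r]P$ and $c_0=\lim_{u\uparrow1/q}(1-qu)^\kappa P(u)$. The function $(1-qu)\zeta(u)$ has no zeros or poles in $|u|<q^{-1/2}$, so expanding $P$ at its singularities on $|u|=1/q$ gives
\[\theta(r)p_r=q^r(r+1)^{\kappa-1}\Bigl(\frac{\delta_0(r)c_0}{\Gamma(\kappa)}+O\Bigl(\frac1{r+1}\Bigr)\Bigr).\]
Here $\delta_0=1$ for the count of all extensions. For failures, $\delta_0(r)=2$ if $q\equiv1\pmod4$, and $\delta_0(r)=1+(-1)^r$ otherwise.

The same expansion gives $q^ip_{r-i}-p_r\ll q^r(r+1)^{\kappa-2}(i+1)^2$ for all $i\ge0$, where $p_{r-i}=0$ for $i>r$. In the fourth row we claim this only for even $i$, which is enough because $G_\chi$ is then even in $u$. Since $G_\chi$ is mild, Lemma~\ref{lem:mild} yields
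\[[u^r](PG_\chi)=p_r\,G_\chi(1/q)+O\bigl(n^\epsilon q^r(r+1)^{\kappa-2}\bigr).\]

Insert this in \eqref{eq:mainterm}, and apply Lemma~\ref{lem:cubic} to the error and Proposition~\ref{prop:average} to the main term. For each parity of $r$, the sum of $(n-r)^{b'-1}(r+1)^{\kappa-1}$ is a Riemann sum for a beta integral. Thus \eqref{eq:mainterm} equals
\[
\frac{c_0c_1c_2}{6\,\Gamma(b'+\kappa)}\,n^{b'+\kappa-1}q^n\Bigl(\frac{\delta_0(0)\delta_1(n)+\delta_0(1)\delta_1(n-1)}2+O\bigl(n^{-\min(\kappa,1)+\epsilon}\bigr)\Bigr).
\]
For all extensions, the fraction in brackets is $1$ and $b'+\kappa=\beta$. For failures, it is $\delta(n)$ and $b'+\kappa=b+\frac12$.

It remains to identify the constant. The lifts of $\chi_v$ to $A_4=V_4\rtimes C_3$ are the cocycles with values in $V_4$, and each class $\xi_v\in H_v$ contains $4/|H_v^{\rm ur}|$ of them. Hence $M_v=\frac13\sum_{\chi_v}x^{\cond\chi_v}Z_v$. The quotient $M_v/(P_v\bar A_v)$ is positive on $[0,1/q]$, is uniformly $1+O(q_v^{-4/3})$ there by \eqref{eq:G}, and equals $\EE_vG_v(1/q)$ at $1/q$. Therefore
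\[c_0c_1c_2=\frac3{|\mu_3(k)|}\lim_{u\uparrow1/q}(1-qu)^{b'+\kappa}\prod_vM_v(u)>0,\]
as required.

Finally, suppose that $\delta(n)=0$. Then $m(F)$ is even for every $F$, so $r=n-m(F)$ is odd. If $p$ is odd, then $\theta(r)=0$ in Lemma~\ref{lem:reciprocity}. If $p=2$, then $r_v$ is even on cyclic characters. In both cases there are no failures.\qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Divide the two formulae of Theorem~\ref{thm:main}. For odd $p$ we have $M_v=\bar A_v+x$ and $M_v^{\fail}=\bar A_v+x/2$. Moreover $\bar A_v(1/q)=1+\gamma_v/q_v$. This is clear for $p\ge5$, and for $p=3$ it follows from $\sum_{l\ge1,\,3\nmid l}(1-q_v^{-1})q_v^{-\lfloor l/3\rfloor-1}=2/q_v$. The product $\prod_v(1-x)^{-1/2}M_v^{\fail}/M_v$ converges uniformly on $[0,1/q]$, which gives the stated value of $c^{\fail}/c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:largeq}]
Fix $n$, write $q$ in place of $q^s$, and let $q\to\infty$. Constants implied by $O$ are now absolute. We have $h(F)\le4^n$, so there are $O_n(q^j)$ elements $\alpha$ with $\deg\fb(\alpha)=j\le n$.

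Let $F$ be ramified, and replace $u$ by $u/q$. By Weil's bound, $Z(1)$ and $Z^{\fail}(1)$ tend coefficientwise to $(1-u)^{-1}$ and $(1-u)^{-1/2}$. For $\alpha\neq1$, the products over $v\nmid\fb(\alpha)$ tend to $1$. These limits are uniform in $F$ and $\alpha$. So \eqref{eq:poisson} and Lemma~\ref{lem:reciprocity} give, for $r\ge1$,
\[q^{-r}N(F,r)\to1,\qquad q^{-r}N^{\fail}(F,r)-\theta(r)\binom{2r}r4^{-r}\to0 .\]
In the same way, \eqref{eq:poisson3} with $S=\emptyset$ tends to $(1-u)^{-2}+2(1+u+u^2)^{-1}$ if $b=2$, and to $3(1-u^2)^{-1}$ if $b=1$. This counts the characters $\chi$ of each conductor degree.

The constant extension contributes $O(q^n)$ quartics. Those with $r=0$ are $\FF_q$-points of a Hurwitz scheme of dimension $n$, which has $O(1)$ geometric components for each value of the invariant $a$ of Section~\ref{sec:torsion}; see \cite[Theorem~3.3 and Propositions~5.1 and~5.8(1)]{DNTW}. As $a=n/2$ when $b=1$, the Lang--Weil estimate bounds their number by $O(n^{b-1}q^n)$ once $q$ is large.

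We sum over $r$, using $\binom{2r}r4^{-r}=(\pi r)^{-1/2}+O(r^{-3/2})$. For $q$ large in terms of $n$, the proportion of failures is
\[\frac{8\delta(n)}{3\sqrt{\pi n}}+O(n^{-1})\quad\text{if }b=2,\qquad\frac{2\delta(n)}{\sqrt{\pi n}}+O(n^{-1})\quad\text{if }b=1.\]
The main term is largest when $q\equiv1\pmod{12}$, which holds for every even $s$.
\end{proof}

\end{document}
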